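\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\qed}{\hfill $\Box$}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\xc}{\mathrm{xc}}
\newcommand{\STAB}{\mathrm{STAB}}

\newtheorem{defi}{Definition}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}

\title{Extended Formulations for Independent Sets in Perfect Graphs of Size
$n^{O(\log^{3/4} n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Clique versus Independent Set problem, one player holds a clique and
another holds an independent set of a known $n$-vertex graph, and they must
decide whether the two sets meet. Yannakakis \cite{Yan} solved it with
$O(\log^2 n)$ bits of communication. He deduced that the stable set polytope of
every perfect graph has a linear extended formulation of size $n^{O(\log n)}$.

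For arbitrary graphs his protocol is optimal up to powers of $\log\log n$
\cite{BBGJK,GPW}. For perfect graphs, the case that motivated it, it has been
open whether the bound can be improved.

We show that it can: $O(\log^{7/4} n)$ bits suffice for every perfect graph.
Hence perfect graphs have extended formulations, and families separating cliques
from independent sets, of size $n^{O(\log^{3/4} n)}$. The proof has a
bounded-depth recursion resembling the one on anti-neighborhoods by which Brandst\"adt and Mosca
\cite{BM} cover the independent sets of $l$claw-free graphs. Whether polynomial
size is possible is not settled here.
\end{abstract}

\section{Introduction}

Graphs are finite and simple, $n \ge 2$ is the number of vertices of the graph
$G$ under consideration, and $\log$ has base $2$. For $U \subseteq V(G)$, we
write $N(U)$ for the set of vertices outside $U$ with a neighbor in $U$, and we
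put $N[U] = U \cup N(U)$. The {\em anti-neighborhood} of $U$ is
$A(U) = V(G) \setminus N[U]$. Braces around single vertices are dropped.

Two disjoint vertex sets form a {\em complete pair} if all edges between them
are present, and an {\em anticomplete pair} if none is. In both cases they form
a {\em pure pair}, and the two sets are its {\em sides}.

A {\em hole} is an induced cycle with at least four vertices. A graph is
{\em $H$-free} if it has no induced copy of $H$. It is {\em perfect} if the
chromatic number equals the clique number in each of its induced subgraphs. If
$G$ is perfect, then neither $G$ nor its complement $\overline{G}$ has a hole of
odd length. In particular $G$ is $C_5$-free. Recall that $C_5$ is isomorphic to
its complement.

In the {\em Clique versus Independent Set} ({\em CIS}) problem for $G$, both
players know $G$, Alice holds a clique $K$, and Bob holds an independent set $I$.
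They must decide whether $K \cap I \ne \emptyset$. Let $\cc(G)$ be the least
number of bits that a deterministic protocol needs in the worst case.

A family ${\cal S}$ of subsets of $V(G)$ is {\em separating} if, for every
independent set $I$ and every clique $K$ disjoint from $I$, some member of
${\cal S}$ contains $I$ and is disjoint from $K$. Let $\sep(G)$ be the least size
of such a family.

The {\em stable set polytope} $\STAB(G)$ is the convex hull of the incidence
vectors of the independent sets of $G$. An {\em extended formulation} of it is a
system of linear equations and inequalities whose solution set projects onto
$\STAB(G)$. Its {\em size} is the number of inequalities, and $\xc(G)$ denotes
the least possible size.

\begin{theo}\label{theo:Yan}{\bf \cite{Yan}}
Every graph $G$ satisfies $\cc(G) = O(\log^2 n)$ and
$\sep(G) \le n^{O(\log n)}$. If $G$ is perfect, then also
$\xc(G) \le n^{O(\log n)}$. \qed
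\end{theo}

Yannakakis asked whether these quasi-polynomial bounds can be lowered, and in
particular whether $\xc(G)$ is polynomial for perfect graphs. For arbitrary
graphs there is almost no room. G\"o\"os \cite{Goos} showed that $\sep(G)$ can be
superpolynomial, and G\"o\"os, Pitassi and Watson \cite{GPW} gave a nearly
matching lower bound on $\cc(G)$. Both conclusions follow from a later result.

\begin{theo}\label{theo:lower}{\bf \cite{BBGJK}}
There are arbitrarily large graphs $G$ with
$\log \sep(G) \ge \log^2 n/(\log\log n)^{O(1)}$. \qed
\end{theo}

For perfect graphs, better bounds are known in subclasses. Comparability graphs
have extended formulations of polynomial size \cite{Yan}. Hu and Laurent
\cite{HL} bound $\xc$ for basic perfect graphs and along decomposition
operations. Lagoutte and Trunck \cite{LT} give polynomial separating families for
perfect graphs with no balanced skew partition.

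Bousquet, Lagoutte and Thomass\'e \cite{BLT1} obtain polynomial separating
families when a split graph is excluded, and also in every hereditary class whose
graphs have pure pairs with sides of linear size. The latter method does not
apply to perfect graphs. They have pure pairs with sides of size $n^{1-o(1)}$
\cite{SSS}, but Fox \cite{Fox} constructed comparability graphs in which every
pure pair has a side of size $O(n/\log n)$. To our knowledge, no bound
$n^{o(\log n)}$ on $\xc(G)$ or on $\sep(G)$ was known for all perfect graphs.

We prove that every perfect graph $G$ satisfies
$$\cc(G) = O(\log^{7/4} n), \qquad \sep(G) \le n^{O(\log^{3/4} n)}, \qquad
\xc(G) \le n^{O(\log^{3/4} n)}.$$
Thus none of the three bounds of Theorem \ref{theo:Yan} is optimal for perfect
graphs. By Theorem \ref{theo:lower}, the first two new bounds fail for general
graphs. The result falls short of the polynomial bound that Yannakakis asked
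about. It also concerns size only: we make no claim about the time needed to
construct the formulation.

The recursion in the proof resembles that of Brandst\"adt and Mosca \cite{BM}, who extend an
argument of Farber \cite{Far}. They cover the independent sets of a graph by a
short list of vertex sets, obtained by passing repeatedly to the
anti-neighborhood of a subgraph containing a claw. This recursion has bounded
depth because $l$ pairwise anticomplete claws are forbidden.

Our recursion uses large dense sets (and, in the complement, large sparse
sets) and approximate anti-neighborhoods. Three dense sets with few
edges between them may occur in a perfect graph. However, they force a large pure
pair, which lets the players discard vertices at the cost of one bit. So the
recursion stops at depth two. A second lemma, based on odd holes, deals with the
vertices that the recursion leaves behind.

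In Section \ref{sec:sparse} we use a standard device from work on pure pairs
\cite{BLT2,CSSS,SSS}: a set is grown one vertex at a time until its neighborhood
reaches a prescribed size. We also need the following theorem of R\"odl.

\begin{theo}\label{theo:Rodl}{\bf \cite{Rod}}
For every graph $H$ and every $\varepsilon > 0$ there is $\rho_0 > 0$ such that
every $H$-free graph on $n$ vertices has a set $X$ of at least $\rho_0 n$
vertices spanning at most $\varepsilon \binom{|X|}{2}$ or at least
$(1-\varepsilon)\binom{|X|}{2}$ edges. \qed
\end{theo}

\section{Cliques and Independent Sets in Arbitrary Graphs}\label{sec:general}

We first recall the protocol of \cite{Yan}. The players maintain a set $U$ that
contains $K \cap I$. In all protocols of this paper, they stop and answer ``yes''
as soon as they find a vertex of $K \cap I$.

\medskip
\noindent {\bf Algorithm Alpha}\\
{\bf Input:} A graph $G$, a clique $K$ (Alice) and an independent set $I$
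(Bob).\\
{\bf Output:} Whether $K \cap I \ne \emptyset$.

\smallskip
\noindent Set $U := V(G)$ and repeat the following.
\begin{enumerate}
\item If some $u \in K \cap U$ has fewer than $|U|/2$ neighbors in $U$, then
Alice sends $u$, Bob says whether $u \in I$, and $U := U \cap N(u)$.
\item Otherwise, if some $v \in I \cap U$ has at least $|U|/2$ neighbors in $U$,
then Bob sends $v$, Alice says whether $v \in K$, and $U := U \cap A(v)$.
\item Otherwise answer ``no''.
\end{enumerate}

Each halving of $U$ costs $O(\log n)$ bits, which gives the first bound of
Theorem \ref{theo:Yan}. For perfect graphs we shall divide $|U|$ by
$2^{\Omega(\log^{1/4} n)}$ at the same cost. The other bounds come from the next
statement, whose short proof we include.

\begin{prop}\label{prop:transfer}{\bf \cite{Yan}}
Every graph $G$ satisfies $\sep(G) \le 2^{\cc(G)}$. If $G$ is perfect, then
$\xc(G) \le n + 2^{\cc(G)}$.
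\end{prop}

{\bf Proof.} Let $L$ be the set of transcripts of an optimal protocol that end
with ``no'', so $|L| \le 2^{\cc(G)}$. The inputs with transcript $\ell \in L$
form a product ${\cal K}_\ell \times {\cal I}_\ell$, and these products partition
the pairs $(K,I)$ with $K \cap I = \emptyset$. The sets
$\bigcup_{I \in {\cal I}_\ell} I$, for $\ell \in L$, therefore form a separating
family.

Now consider the system
$$x \ge 0, \qquad z \ge 0, \qquad
\sum_{v \in K} x_v + \sum_{\ell:\, K \in {\cal K}_\ell} z_\ell = 1
\quad \mbox{for every clique } K.$$
The incidence vector $x$ of an independent set $I$ extends to a solution: put
$z_\ell = 1$ if $I \in {\cal I}_\ell$, and $z_\ell = 0$ otherwise. By convexity,
every point of $\STAB(G)$ extends to a solution. Conversely, every solution has
$x \ge 0$ and $\sum_{v \in K} x_v \le 1$ for all cliques $K$. For perfect $G$,
these inequalities describe $\STAB(G)$ \cite{Chv}. \qed

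\section{Sparse and Dense Sets in Perfect Graphs}\label{sec:sparse}

From now on let $\eta = 1/1000$.

\begin{defi}
Let $Y \subseteq V(G)$ be nonempty. A vertex $v \in V(G)$ is {\em light on $Y$}
if $|N[v] \cap Y| \le \eta |Y|$, and {\em heavy on $Y$} if
$|Y \setminus N(v)| \le \eta |Y|$. The set $Y$ is {\em $\varepsilon$-sparse} if
$|N[v] \cap Y| \le \varepsilon |Y|$ for all $v \in Y$, and
{\em $\varepsilon$-dense} if $|Y \setminus N(v)| \le \varepsilon |Y|$ for all
$v \in Y$. For $\varepsilon = \eta$ we just say {\em sparse} and {\em dense}.
\end{defi}

No vertex is both light and heavy on the same set. Passing to $\overline{G}$
exchanges light with heavy, sparse with dense, complete with anticomplete, and
cliques with independent sets. So each lemma of this section has a complementary
form, which we use without stating it separately.

\subsection{A Basic Lemma on Odd Holes}

If Alice sends a vertex $u$, then all of $A(u)$ can be discarded. The next lemma
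says that either she has a vertex that eliminates nearly all vertices light on
$Y$, or she can discard part of $Y$ by pointing to a member of a short list.

\begin{lemm}\label{lemm:basic}
Let $G$ have no odd hole, let $Y$ be a sparse set, let $W$ be a set of vertices
that are light on $Y$, and let $0 < \theta \le 1$. Then there is a family
${\cal D}$ of $O(\theta^{-1} \log n)$ subsets of $Y$, each of size at least
$\eta |Y|$, such that every clique $K$ satisfies one of the following.
\begin{itemize}
\item[$(i)$] $K$ is disjoint from some member of ${\cal D}$.
\item[$(ii)$] Some vertex of $K$ has at most $\theta |W|$ neighbors in $W$.
\end{itemize}
\end{lemm}

{\bf Proof.} Put $y = |Y|$. If $W = \emptyset$, take ${\cal D} = \{Y\}$. If $Y$
contains an anticomplete pair with both sides of size at least $\eta y$, let
${\cal D}$ consist of these sides, since no clique meets both. So assume that
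$W \ne \emptyset$ and that
\begin{equation}\label{eq:touch}
\mbox{any two disjoint subsets of $Y$ of size at least $\eta y$ are joined by an
edge.}
\end{equation}

{\bf Step 1: a connected set and its anti-neighborhood.}
Some component of $G[Y]$ has at least $y/2$ vertices. Otherwise the components
could be divided into two groups with at least $y/4$ vertices each, contrary to
(\ref{eq:touch}). Grow a connected set $C$ in this component, one vertex at a
time, until $|N[C] \cap Y| \ge y/4$. Since $Y$ is sparse,
$|N[C] \cap Y| \le y/4 + \eta y$. Put
$$T = N(C) \cap Y, \qquad Z = A(C) \cap Y.$$
Then $|Z| \ge 0.7y$. By (\ref{eq:touch}) we have $|C| < \eta y$, and so
$|T| \ge y/5$.

\smallskip
{\bf Step 2: a random second layer.}
A {\em layer} is a triple $(T_0,B,\varphi)$ such that $T_0 \subseteq T$, the set
$B = N(T_0) \cap Z$ satisfies $y/20 \le |B| \le y/10$, and $\varphi$ maps each
$b \in B$ to a neighbor of $b$ in $T_0$.

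For every $T' \subseteq T$ with $|T'| \ge |T|/2$ there is a layer with
$T_0 \subseteq T'$. Indeed, by (\ref{eq:touch}), fewer than $\eta y$ vertices of
$Z$ have no neighbor in $T'$. A minimal $T_0 \subseteq T'$ with
$|N(T_0) \cap Z| \ge y/20$ has at most $y/20 + \eta y$ neighbors in $Z$.

Let $f$ be any probability distribution on $T$. At least half of the vertices
$t \in T$ have $f(t) \le 2/|T|$. Hence there is a layer with
$f(\varphi(b)) \le 2/|T|$ for all $b \in B$. Apply the minimax theorem to the
finite game in which one side picks a layer, the other picks $t \in T$, and the
payoff is $|\varphi^{-1}(t)|/|B|$. We obtain a random layer such that
\begin{equation}\label{eq:spread}
\mathbb{E}\left[\,|\varphi^{-1}(t)|/|B|\,\right] \le 2/|T|
\quad \mbox{for every } t \in T.
\end{equation}
Let $Y' = \{u \in Z : \Pr[u \in B] \le 1/4\}$. As $|B| \le y/10$, we have
$|Z \setminus Y'| \le 0.4y$, and so $|Y'| \ge 0.3y$.

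\smallskip
{\bf Step 3: a list for each vertex of $W$.}
For $w \in W$ and a layer $(T_0,B,\varphi)$ we define a list ${\cal L}(w)$ of at
most $17$ subsets of $Y$, each of size at least $\eta y$.

If there is no edge between $N(w) \cap Z$ and $T \cap A(w)$, the list consists of
$T \cap A(w)$ alone. This set has at least $y/5 - \eta y$ vertices.

Otherwise fix such an edge $az$, independently of the layer, with
$a \in N(w) \cap Z$ and $z \in T \cap A(w)$. Put $Q = \{w,a,z\}$ and
$T^* = T \cap A(Q)$. The graph $G[Q \cup C]$ is connected. All three vertices of
$Q$ are light on $Y$, so $|N[Q] \cap Y| \le 3\eta y$.

For a set $\tau$ with $w \in \tau \subseteq Q$ and for $t \in T^*$, let
$d_\tau(t)$ be the least number of vertices of a path in $G[Q \cup C]$ from a
vertex of $\tau$ to a neighbor of $t$. Such a path exists because $t$ has a
neighbor in $C$. Moreover $d_\tau(t) \ge 2$, because $t$ has no neighbor in $Q$.
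For $p \in \{0,1\}$ put
$$T_{\tau,p} = \{t \in T^* : d_\tau(t) \equiv p \!\!\pmod 2\}, \qquad
B_{\tau,p} = \{b \in B \cap A(Q) : \varphi(b) \in T_{\tau,p}\}.$$
The list consists of $T^*$ and of those sets $T_{\tau,p}$ and $B_{\tau,p}$ that
have at least $\eta y$ vertices.

\smallskip
{\bf Claim.} {\em Let $u \in Y'$ and $w \in W \cap N(u)$. With probability at
least $1/2$ over the random layer, $N[u]$ is disjoint from a member of
${\cal L}(w)$.}

\smallskip
{\bf Case 1:} There is no edge between $N(w) \cap Z$ and $T \cap A(w)$.

Since $u \in N(w) \cap Z$, the set $N[u]$ is disjoint from $T \cap A(w)$.

{\bf Case 2:} The edge $az$ exists and $u = a$.

Then $N[u]$ is disjoint from $T^*$.

{\bf Case 3:} The edge $az$ exists and $u \ne a$.

Then $u \notin Q \cup C$, and $u$ has no neighbor in $C$. Let
$\tau = N(u) \cap Q$, and note that $w \in \tau$. We first show:
\begin{equation}\label{eq:parity}
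\mbox{if $u \notin B$, then for each $p$ the set $N[u]$ is disjoint from
$T_{\tau,p}$ or from $B_{\tau,p}$.}
\end{equation}
Suppose not. As $u \notin T \cup B$, the vertex $u$ has neighbors
$t \in T_{\tau,p}$ and $b \in B_{\tau,p}$. Let $P$ and $P'$ be paths attaining
$d_\tau(t)$ and $d_\tau(\varphi(b))$. By minimality both paths are induced, and
on each of them only the first vertex is adjacent to $u$. Likewise, only the last
vertex of $P$ is adjacent to $t$, and only the last vertex of $P'$ is adjacent to
$\varphi(b)$.

Thus $u,P,t$ form a hole of length $d_\tau(t) + 2$. Next, $b$ lies in
$A(Q) \cap A(C)$. Also $u$ is not adjacent to $\varphi(b) \in T_0$, because
$u \in Z \setminus B$. Thus $u,P',\varphi(b),b$ form a hole of length
$d_\tau(\varphi(b)) + 3$. Since $d_\tau(t) \equiv d_\tau(\varphi(b)) \pmod 2$,
one of these two holes is odd. This contradiction proves (\ref{eq:parity}).

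Call $t \in T$ {\em bad} if it lies in $N[Q]$ or in a set $T_{\tau,p}$ with fewer
than $\eta y$ vertices. This notion does not depend on the layer, and at most
$5\eta y$ vertices are bad. By (\ref{eq:spread}), the expected fraction of
vertices $b \in B$ with $\varphi(b)$ bad is at most $10 \eta y/|T| \le 0.05$. So
with probability at least $0.9$ this fraction is at most $1/2$.

In that event, at least $y/40 - 3\eta y \ge 2\eta y$ vertices
$b \in B \cap A(Q)$ have $\varphi(b)$ not bad. Hence, for some $p$, both
$T_{\tau,p}$ and $B_{\tau,p}$ belong to ${\cal L}(w)$. Since $u \notin B$ with
probability at least $3/4$, the claim follows from (\ref{eq:parity}).

\smallskip
{\bf Step 4: sampling.}
Make $M = \lceil 2\theta^{-1} \ln(2n) \rceil$ independent trials. In each trial
choose a uniform $w \in W$ and, independently, a random layer. Let ${\cal D}$
consist of $Y'$ and the members of the $M$ resulting lists.

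Let $u \in Y'$ have more than $\theta|W|$ neighbors in $W$. By the claim, each
trial gives a set disjoint from $N[u]$ with probability at least $\theta/2$. All
trials fail with probability at most $e^{-M\theta/2} \le 1/(2n)$. So we can fix
an outcome in which every such $u$ has a successful trial.

Now let $K$ be a clique. If $K \cap Y' = \emptyset$, then $(i)$ holds. Otherwise
take $u \in K \cap Y'$. Either $u$ satisfies $(ii)$, or $N[u]$ is disjoint from a
member of ${\cal D}$. In the latter case $(i)$ holds, since $K \subseteq N[u]$.
\qed

\subsection{Sparse and Dense Sets in $C_5$-Free Graphs}

The first two statements produce a few sparse or dense sets such that every
vertex is light or heavy on one of them.

\begin{prop}\label{prop:Rodl}
There are constants $\rho > 0$ and $n_0$ such that, in a $C_5$-free graph, every
vertex set $R$ with $|R| \ge n_0$ contains an $\eta^4$-sparse or $\eta^4$-dense
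set $X$ with $|X| \ge \rho |R|$.
\end{prop}

{\bf Proof.} Apply Theorem \ref{theo:Rodl} to $G[R]$ with
$\varepsilon = \eta^4/8$, obtaining a set $X_0$. By complementation, assume that
$X_0$ spans at most $\varepsilon\binom{|X_0|}{2}$ edges. Let $X$ consist of the
vertices of $X_0$ with at most $2\varepsilon|X_0|$ neighbors in $X_0$. Then
$|X| \ge |X_0|/2$, and each vertex of $X$ has at most $\eta^4|X|/2$ neighbors in
$X$. So $X$ is $\eta^4$-sparse once $|X| \ge 2\eta^{-4}$. Take $\rho = \rho_0/2$
and $n_0 = \lceil 2\eta^{-4}/\rho \rceil$. \qed

\begin{lemm}\label{lemm:parts}
Let $G$ be $C_5$-free. Let $X$ be an $\eta^4$-sparse set that contains no
anticomplete pair with both sides of size at least $\eta^4|X|$. Then $X$ has a
partition into at most four sparse sets, each of size at least $\eta^2|X|$, such
that every vertex of $G$ is light or heavy on at least one of them.
\end{lemm}

{\bf Proof.} Put $x = |X|$. Every vertex of $X$ is light on every subset of $X$
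of size at least $\eta^3 x$. In particular all such subsets are sparse.

Start with the partition $\{X\}$. If some vertex $w$ is neither light nor heavy
on any part, divide each part into the neighbors and the non-neighbors of $w$.
Repeat this at most three times. The vertices used are distinct and lie outside
$X$, and after $j$ divisions each part has at least $\eta^j x$ vertices. If the
process stops after at most two divisions, we are done.

Otherwise there are $w_1,w_2,w_3 \notin X$ such that each of the eight possible
patterns of adjacency to them is shown by at least $\eta^3 x$ vertices of $X$.
Let $X_i$ be the set of vertices of $X$ adjacent to $w_i$ and to neither of the
other two.

{\bf Case 1:} Two of $w_1,w_2,w_3$, say $w_1$ and $w_2$, are nonadjacent.

Take $c \in X$ adjacent to both. The sets $X_1 \cap A(c)$ and $X_2 \cap A(c)$
have at least $(\eta^3 - \eta^4)x \ge \eta^4 x$ vertices each. So there is an
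edge $a_1a_2$ with $a_i \in X_i \cap A(c)$. Then $c,w_1,a_1,a_2,w_2$ induce a
$C_5$.

{\bf Case 2:} The vertices $w_1,w_2,w_3$ are pairwise adjacent.

Fewer than $\eta^4 x$ vertices of $X_2$ have no neighbor in $X_1$. So there is a
minimal $X' \subseteq X_1$ with at least $\eta^4 x$ neighbors in $X_2$ or at
least $\eta^4 x$ neighbors in $X_3$, say in $X_2$. By minimality, $X'$ has at
most $2\eta^4 x$ neighbors in $X_3$. Hence there is an edge $a_2a_3$ with
$a_2 \in X_2 \cap N(X')$ and $a_3 \in X_3 \cap A(X')$. Let $a_1 \in X'$ be a
neighbor of $a_2$. Then $w_1,a_1,a_2,a_3,w_3$ induce a $C_5$. \qed

\medskip
The next two lemmas will bound the depth of the recursion. Both use the following
remark. Suppose that $Y_1$ is sparse and that every vertex of $Y_2$ is heavy on
$Y_1$. Then $Y_1 \cap Y_2 = \emptyset$, and there are at most $\eta|Y_1||Y_2|$
non-edges between the two sets. So at most $|Y_1|/10$ vertices of $Y_1$ have more
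than $10\eta|Y_2|$ non-neighbors in $Y_2$.

\begin{lemm}\label{lemm:mixed}
Let $G$ be $C_5$-free, let $Y_1$ be sparse, and let $Y_2$ be dense. Suppose that
every vertex of $Y_2$ is heavy on $Y_1$, and that some vertex $z$ is heavy on
$Y_1$ and light on $Y_2$. Then there is a complete pair $P_1 \subseteq Y_1$,
$P_2 \subseteq Y_2$ with $|P_i| \ge |Y_i|/10$ for $i = 1,2$.
\end{lemm}

{\bf Proof.} Let $Z_1$ be the set of vertices of $Y_1 \cap N(z)$ with at most
$10\eta|Y_2|$ non-neighbors in $Y_2$, and let $Z_2 = Y_2 \cap A(z)$. Then
$|Z_i| \ge 0.8|Y_i|$. If $Z_1,Z_2$ is a complete pair, we are done. Otherwise
take nonadjacent $x_1 \in Z_1$ and $x_2 \in Z_2$, and put
$$P_1 = Y_1 \cap N(z) \cap N(x_2) \cap A(x_1), \qquad
P_2 = Y_2 \cap A(z) \cap N(x_1) \cap N(x_2).$$
Then $|P_1| \ge (1-3\eta)|Y_1|$ and $|P_2| \ge (1-12\eta)|Y_2|$. If
$p_1 \in P_1$ and $p_2 \in P_2$ were nonadjacent, then $z,x_1,p_2,x_2,p_1$ would
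induce a $C_5$. \qed

\begin{lemm}\label{lemm:three}
Let $G$ be $C_5$-free, and let $Y_1,Y_2,Y_3$ be sparse sets such that every
vertex of $Y_j$ is heavy on $Y_i$ whenever $i < j$. Then for some $i \ne j$ there
is a complete pair $P_i \subseteq Y_i$, $P_j \subseteq Y_j$ with
$|P_i| \ge |Y_i|/10$ and $|P_j| \ge |Y_j|/10$.
\end{lemm}

{\bf Proof.} The three sets are disjoint. Let $Z_i$ be the set of vertices of
$Y_i$ that have at most $10\eta|Y_j|$ non-neighbors in $Y_j$ for both $j \ne i$.
By the remark, $|Z_i| \ge 0.8|Y_i|$.

{\bf Case 1:} For some $\{i,j,k\} = \{1,2,3\}$ there are $x_i \in Z_i$,
$x_j \in Z_j$ and $x_k \in Z_k$ such that $x_ix_j$ is the only edge among them.

Put
$$P_i = Y_i \cap N(x_k) \cap N(x_j) \cap A(x_i), \qquad
P_j = Y_j \cap N(x_k) \cap N(x_i) \cap A(x_j).$$
These sets contain at least a $(1-21\eta)$-fraction of $Y_i$ and of $Y_j$. If
$p_i \in P_i$ and $p_j \in P_j$ were nonadjacent, then $x_k,p_i,x_j,x_i,p_j$
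would induce a $C_5$.

{\bf Case 2:} There is no such triple.

This means that whenever a vertex of one of $Z_1,Z_2,Z_3$ has a non-neighbor in
each of the other two sets, those two non-neighbors are nonadjacent. Let $Z'$ be
the set of vertices of $Z_1$ that have non-neighbors in both $Z_2$ and $Z_3$.

{\bf Case 2.1:} $|Z_1 \setminus Z'| \ge 0.4|Y_1|$.

Then at least $0.2|Y_1|$ vertices of $Z_1$ form a complete pair with $Z_2$, or at
least $0.2|Y_1|$ form one with $Z_3$.

{\bf Case 2.2:} $|Z'| \ge 0.4|Y_1|$.

For $x \in Z'$ let $M(x) = Z_2 \setminus N(x)$. We claim that any two of these
sets are equal or disjoint. Let $v \in M(x) \cap M(x')$, and let $z \in Z_3$ be a
non-neighbor of $x$. Applying the rule of Case 2 at $x$ shows that $z$ has no
neighbor in $M(x)$. Applying it at $v$ shows that $z$ is not adjacent to $x'$.
Applying it at $z$ now gives $M(x) \subseteq M(x')$. The claim follows by
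symmetry.

Partition $Z'$ into classes according to $M(x)$. The vertices of a class have a
common non-neighbor in $Z_2$, so each class has at most $10\eta|Y_1|$ vertices.
We can therefore divide the classes into two groups, each with at least
$|Y_1|/10$ vertices. The unions of the sets $M(x)$ over the two groups are
disjoint, so one of them has at most $|Z_2|/2$ vertices. The corresponding group
forms a complete pair with the remaining vertices of $Z_2$, of which there are at
least $0.4|Y_2|$. \qed

\section{Cliques and Independent Sets in Perfect Graphs}\label{sec:perfect}

Throughout this section, neither $G$ nor $\overline{G}$ has an odd hole. All
choices that do not depend on $K$ or $I$ are made by rules fixed in advance, so
they cost no communication.

A set is {\em cleared} once both players know that it is disjoint from
$K \cap I$. Given a pure pair, they can clear one of its sides with one bit. If
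the pair is complete, Bob names a side disjoint from $I$. If it is anticomplete,
Alice names a side disjoint from $K$.

Put
$$g = \max\{14, \lceil \log^{1/4} n \rceil\}, \qquad \theta = 2^{-g}.$$
The protocol runs in phases. In each phase, $m$ is the number of candidates for
$K \cap I$ at the start of the phase. The aim is to find the following object
before any vertex name is sent.

\begin{defi}\label{defi:good}
A set $W \subseteq V(G)$ is {\em good} if one of the following holds.
\begin{itemize}
\item[$(i)$] $|W| \le \theta m$.
\item[$(ii)$] Alice has announced that some $u \in K$ satisfies
$|W \cap N(u)| \le \theta m$.
\item[$(iii)$] Bob has announced that some $v \in I$ satisfies
$|W \cap A(v)| \le \theta m$.
\end{itemize}
A {\em good family for} $R$ is a family of good subsets of $R$ that covers all
vertices of $R$ outside the cleared sets.
\end{defi}

If $Y$ is sparse, we say that the vertices light on $Y$ {\em agree with} $Y$,
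that those heavy on $Y$ {\em oppose} $Y$, and that Alice {\em owns} $Y$. If $Y$
is dense, then the heavy vertices agree with $Y$, the light vertices oppose $Y$,
and Bob owns $Y$. Thus the vertices that oppose a dense set form its approximate
anti-neighborhood.

A {\em chain} is a sequence $(Y_1,\ldots,Y_l)$ with $0 \le l \le 2$, whose
members are all sparse or all dense, and in which every vertex of $Y_2$ opposes
$Y_1$ if $l = 2$.

\medskip
\noindent {\bf Algorithm Gamma$(l)$}, for $l \in \{0,1,2\}$\\
{\bf Input:} A chain $(Y_1,\ldots,Y_l)$ and a set $R$ with $|R| \le m$, all of
whose vertices oppose every $Y_i$.\\
{\bf Output:} Either (A) a good family for $R$, or (B) an index $i$ and a cleared
set $D \subseteq Y_i$ with $|D| \ge |Y_i|/10$.

\smallskip
\noindent {\bf While} $|R| > \theta m$, {\bf do} the following round.
\begin{enumerate}
\item{} [Small sets] If $|R| < n_0$, choose $v \in R$ and let the players say
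whether $v \in K$ and whether $v \in I$. Remove $v$ from $R$ and end the round.

\item{} [Choice of sparse or dense sets] Choose $X \subseteq R$ by Proposition
\ref{prop:Rodl}. If $X$ contains a pure pair with both sides of size at least
$\eta^4|X|$, clear one side, remove it from $R$ and end the round. Otherwise let
${\cal P}$ be the partition of $X$ given by Lemma \ref{lemm:parts}, and set
${\cal F} := \emptyset$.

\item {\bf For each} $Y \in {\cal P}$ {\bf do}:
\begin{itemize}
\item[(a)] [Agreeing vertices] Let $W$ be the set of vertices of $R$ that agree
with $Y$, and let ${\cal D}$ be given by Lemma \ref{lemm:basic}.

If the set held by the owner of $Y$ is disjoint from a member of ${\cal D}$, the
owner names such a member. Remove it from $R$ and end the round.

Otherwise the owner announces that $W$ is good. Add $W$ to ${\cal F}$.

\item[(b)] [Opposing vertices] Let $R'$ be the set of vertices of $R$ that oppose
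$Y$. If $R' = \emptyset$, go on to the next member of ${\cal P}$.

If $(Y_1,\ldots,Y_l,Y)$ is a chain, run Gamma$(l+1)$ on this chain and $R'$. If
it is not a chain, take a pure pair from Lemma \ref{lemm:mixed} or Lemma
\ref{lemm:three} and clear one side. There are three possible results:
\begin{itemize}
\item[--] A good family for $R'$. Add its members to ${\cal F}$.
\item[--] A cleared set $D \subseteq Y$ with $|D| \ge |Y|/10$. Remove $D$ from
$R$ and end the round.
\item[--] A cleared set $D \subseteq Y_i$ with $|D| \ge |Y_i|/10$. {\bf Return}
$i$ and $D$.
\end{itemize}
\end{itemize}

\item {\bf Return} ${\cal F}$.
\end{enumerate}
If the loop ends because $|R| \le \theta m$, {\bf return} $\{R\}$.

\begin{prop}\label{prop:defined}
Steps $2$ and $3$ of Algorithm Gamma$(l)$ are well defined, and the announcements
made in Step $3(a)$ are true.
\end{prop}

{\bf Proof.} In Step 2, Lemma \ref{lemm:parts} applies in $G$ if $X$ is
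$\eta^4$-sparse, and in $\overline{G}$ if $X$ is $\eta^4$-dense. So every
$Y \in {\cal P}$ is sparse or dense.

In Step 3(a), we apply Lemma \ref{lemm:basic} in $G$ to the clique $K$ if $Y$ is
sparse. If $Y$ is dense, we apply it in $\overline{G}$, where $I$ is a clique.
When outcome $(i)$ of that lemma fails, outcome $(ii)$ holds. Since $|W| \le m$,
the announcement is then true.

In Step 3(b), every vertex of $Y \cup R'$ opposes every $Y_i$, because
$Y \cup R' \subseteq R$. So if $(Y_1,\ldots,Y_l,Y)$ is a chain, the recursive
call has a valid input. If it is not a chain, then $l \ge 1$, and by
complementation we may assume that $Y_1$ is sparse.

{\bf Case 1:} $Y$ is dense.

Every vertex of $Y$ is heavy on $Y_1$. Any $z \in R'$ is heavy on $Y_1$ and light
on $Y$. So Lemma \ref{lemm:mixed} applies to $Y_1$ and $Y$.

{\bf Case 2:} $Y$ is sparse.

Then $l = 2$, and Lemma \ref{lemm:three} applies to $Y_1,Y_2,Y$.

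In both cases, each side of the pure pair contains at least a tenth of $Y$ or of
some $Y_i$, as required. \qed

\medskip
We now bound the size of the output and the amount of communication.

\begin{lemm}\label{lemm:correct}
If Algorithm Gamma$(l)$ returns a family, then it is a good family for the input
set $R$. It has at most $4$, $20$ or $84$ members for $l = 2$, $1$ or $0$,
respectively.
\end{lemm}

{\bf Proof.} We use downward induction on $l$. Only cleared vertices are ever
removed from $R$. So the statement holds if the algorithm returns $\{R\}$.

Suppose that it returns ${\cal F}$ in Step 4. By Lemma \ref{lemm:parts}, every
vertex of the current set $R$ agrees with or opposes some $Y \in {\cal P}$. In
the first case it lies in the good set $W$ added for $Y$. In the second case it
lies in $R'$, and a good family for $R'$ was added. Hence ${\cal F}$ is a good
family.

Let $k_l$ be the largest possible number of members. Gamma$(2)$ makes no
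recursive call, so $k_2 \le 4$. For $l < 2$ we have $k_l \le 4(1 + k_{l+1})$.
\qed

\begin{lemm}\label{lemm:cost}
Algorithm Gamma$(l)$ terminates and uses $O(g^{4-l})$ bits.
\end{lemm}

{\bf Proof.} Let $\delta = \min\{1/n_0, \rho\eta^4\}$, an absolute constant. A
round that does not return removes from $R$ one of the following:
\begin{itemize}
\item one of fewer than $n_0$ vertices, in Step 1;
\item at least $\eta^4|X|$ vertices, in Step 2;
\item at least $\eta|Y| \ge \eta^3|X|$ vertices, in Step 3.
\end{itemize}
Since $|X| \ge \rho|R|$, it removes at least $\delta|R|$ vertices. Initially
$|R| \le m$, and $(1-\delta)^{g/\delta} \le \theta$. So there are $O(g)$ rounds.

One execution of Step 3(a) costs
$O(\log(|{\cal D}|+1)) = O(g + \log\log n) = O(g)$ bits. Apart from at most four
such executions and at most four recursive calls, a round costs $O(1)$ bits. Thus
the worst-case cost $f_l$ of Gamma$(l)$ satisfies $f_2 = O(g^2)$, and
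$f_l = O(g)\cdot(g + f_{l+1})$ for $l < 2$. \qed

\medskip
Outcome (B) is impossible for the empty chain. So Lemmas \ref{lemm:correct} and
\ref{lemm:cost} give the following.

\begin{coro}\label{coro:family}
For any set $U$ with $|U| = m$, Algorithm Gamma$(0)$ uses $O(\log n)$ bits and
either finds a vertex of $K \cap I$ or returns a good family for $U$ with at most
$84$ members. \qed
\end{coro}

The announced vertices are sent only after this family is complete.

\medskip
\noindent {\bf Algorithm Perfect-CIS}\\
{\bf Input:} A graph $G$ with no odd hole in $G$ or $\overline{G}$, a clique $K$
(Alice) and an independent set $I$ (Bob).\\
{\bf Output:} Whether $K \cap I \ne \emptyset$.

\smallskip
\noindent Set $U := V(G)$. {\bf While} $U \ne \emptyset$, {\bf do} the following
phase.
\begin{itemize}
\item[(1)] Set $m := |U|$, and let ${\cal F}$ be the result of Gamma$(0)$ on the
empty chain and $U$.
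\item[(2)] For each $W \in {\cal F}$ announced by Alice, she sends a vertex $u$
as in Definition \ref{defi:good}$(ii)$, and Bob says whether $u \in I$. Replace
$W$ by $W \cap N(u)$.

For each $W \in {\cal F}$ announced by Bob, he sends a vertex $v$ as in
Definition \ref{defi:good}$(iii)$, and Alice says whether $v \in K$. Replace $W$
by $W \cap A(v)$.
\item[(3)] Let $U$ be the union of the members of ${\cal F}$.
\end{itemize}
When $U = \emptyset$, answer ``no''.

\begin{theo}\label{theo:main}
Algorithm Perfect-CIS decides whether $K \cap I \ne \emptyset$ with
$O(\log^{7/4} n)$ bits of communication.
\end{theo}

{\bf Proof.} {\em Correctness}: The answer ``yes'' is given only when a common
vertex has been found. We check that $K \cap I \subseteq U$ holds as long as the
protocol runs. By Corollary \ref{coro:family}, the members of ${\cal F}$ cover
$K \cap I$ after step (1). If $u \in K \setminus I$, then
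$K \cap I \subseteq N(u)$. If $v \in I \setminus K$, then
$K \cap I \subseteq A(v)$. So they still cover $K \cap I$ after step (2).

{\em Communication bound}: Step (1) costs $O(\log n)$ bits by Corollary
\ref{coro:family}. Step (2) sends at most $84$ vertices and so also costs
$O(\log n)$ bits. After step (2), each member of ${\cal F}$ has at most
$\theta m$ vertices. Since $g \ge 14$, the new set $U$ satisfies
$$|U| \le 84 \cdot 2^{-g} m \le 2^{-g/2} m.$$
Hence there are at most $2(\log n)/g + 1 = O(\log^{3/4} n)$ phases. \qed

\medskip
Theorem \ref{theo:main} and Proposition \ref{prop:transfer} together give our
main result.

\begin{coro}\label{coro:main}
Every perfect graph $G$ on $n$ vertices satisfies $\cc(G) = O(\log^{7/4} n)$. It
has a separating family of size $n^{O(\log^{3/4} n)}$, and $\STAB(G)$ has an
extended formulation of size $n^{O(\log^{3/4} n)}$. \qed
\end{coro}

\end{document}
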